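\documentclass[leqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\title[Quotients of class groups by growing sets of primes]{Two-torsion in quotients of class groups by growing sets of primes}
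\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Cl(K)_S$ be the quotient of the class group of $K$ by the primes above a set $S$ of rational primes. For fixed $S$, Klagsbrun found the average size of $\Cl(K)_S[2]$ over cubic fields. We prove his formula uniformly in $S$, and extend it to the fields of any odd degree defined by binary forms. For cubic fields of discriminant at most $D$, the set $S$ may be any set of primes up to $D^{1/12-\eps}$. The error term saves a power of $D$ even when the product of the primes in $S$ is an arbitrarily large fixed power of $D$. We obtain an asymptotic count of the non-trivial classes when $S$ consists of all primes up to $c\log D\log\log\log D$, and for almost all $S$ of size up to $c\log D$. The last range is optimal apart from the constant.
\end{abstract}
\maketitle

\section{Introduction}

Bhargava \cite{Bh1} determined the average size of $\Cl(K)[2]$ over cubic fields, and Bhargava and Varma \cite{BV} treated narrow class groups and local conditions. For a finite set $S$ of rational primes, let $\Cl(K)_S$ and $\Cl(K)^+_S$ be the quotients of the class group and the narrow class group by the classes of all primes above $S$. Klagsbrun \cite{Kl} proved the following.

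\begin{thm}[Klagsbrun]\label{thm:K}
Fix $S$, and let $\mu_p=\frac{5p^2+4p+8}{8(p^2+p+1)}$. When $S_3$-cubic fields are ordered by absolute discriminant,
\begin{enumerate}[(i)]
\item $\Cl(K)_S[2]$ has average size $1+\frac14\prod_{p\in S}\mu_p$ for totally real $K$ and $1+\frac12\prod_{p\in S}\mu_p$ for complex $K$, and
\item $\Cl(K)^+_S[2]$ has average size $1+\prod_{p\in S}\mu_p$ for totally real $K$.
\end{enumerate}
\end{thm}

Here $S$ is chosen before the discriminant grows. The theorem therefore does not say how many primes, in terms of the discriminant, may be needed to generate a class group. Our aim is to let $S$ grow with the discriminant. We do this in every odd degree.

Let $n\ge3$ be odd and fix a signature $(r_1,r_2)$. An irreducible integral binary $n$-ic form $f$ defines a field $K_f$ and an order $R_f\subset K_f$. Call $f$ \emph{maximal} if $R_f$ is the maximal order. Let $\cF(X)$ be one of the following sets of maximal forms with Galois group $S_n$ and signature $(r_1,r_2)$:
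\begin{itemize}
\item[(D)] for $n=3$, one form for each cubic field with $|\Disc(K)|\le X^4$;
\item[(H)] for any odd $n$, all forms with coefficients in $[-X,X]$.
\end{itemize}
Family (D) is that of Theorem \ref{thm:K}, and family (H) is that of Ho, Shankar and Varma \cite{HSV}. All averages are over $K=K_f$ with $f\in\cF(X)$.

Let $g_p$ be the number of primes of $K$ above $p$, and let $\E_p$ denote the mean over maximal forms with coefficients in $\Z_p$. Put
\[
\mu_p=\E_p\big(2^{1-g_p}\big)=2^{1-2n}\binom{2n}{n}+O(1/p).
\]
For $n=3$ this is the constant in Theorem \ref{thm:K}. We measure $S$ by $q_S=\prod_{p\in S}p$ and $\rho=\log q_S/\log X$.

\begin{thm}\label{thm:main}
Let $\eps>0$. There are $C,\delta>0$, depending only on $n$ and $\eps$, such that for large $X$ and every set $S$ of primes $p\le X^{1/n-\eps}$,
\begin{enumerate}[(i)]
\item the average size of $\Cl(K)_S[2]$ is $\displaystyle 1+2^{1-r_1-r_2}\prod_{p\in S}\mu_p+O(\cE)$, and
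\item the average size of $\Cl(K)^+_S[2]$ is $\displaystyle 1+2^{-r_2}\prod_{p\in S}\mu_p+O(\cE)$,
\end{enumerate}
where $\cE=C^{|S|}X^{-\delta\exp(-C\rho)}$.
\end{thm}

Theorem \ref{thm:K} is the case of family (D) with $S$ fixed. If $q_S\le X^A$ for any fixed $A$, then $C^{|S|}=X^{o(1)}$, so $\cE$ is at most a negative power of $X$. Thus $q_S$ may be far larger than the number of fields in the family.

\begin{cor}\label{cor:ranges}
There is $c=c(n,\eps)>0$ such that the following hold for $S$ as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item Both formulas hold with error $O((\log X)^{-c})$, whatever the size of $S$.
\item If $|S|\le c\log\log X$ or $\log q_S\le c\log X\log\log\log X$, then the average number of non-trivial elements of $\Cl(K)_S[2]$ is
\[
\big(1+O(e^{-\sqrt{\log X}})\big)\,2^{1-r_1-r_2}\prod_{p\in S}\mu_p .
\]
\item There are infinitely many $S_n$-fields $K$ of signature $(r_1,r_2)$ such that one subgroup of index two in $\Cl(K)$ contains all primes above all
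\[
p\le c\log|\Disc(K)|\,\log\log\log|\Disc(K)|.
\]
\end{enumerate}
\end{cor}

Part (iii) is an analogue of the Graham--Ringrose bound for the least quadratic non-residue \cite{GR}. As in \cite{Kl}, the formula simplifies when splitting types are prescribed. It becomes the value predicted by the Cohen--Lenstra model \cite{CL} for a quotient by random elements.

\begin{thm}\label{thm:types}
Let $S$ be as in Corollary \ref{cor:ranges}(ii). For each $p\in S$, prescribe the factorization type of some separable binary $n$-ic form over $\F_p$, and put $r=\sum_{p\in S}(g_p-1)$. Over the forms in $\cF(X)$ with these types, the average number of non-trivial elements of $\Cl(K)_S[2]$ is $\big(1+O(e^{-\sqrt{\log X}})\big)2^{1-r_1-r_2-r}$.
\end{thm}

An asymptotic formula for the non-trivial elements must fail once $|S|$ exceeds a large multiple of $\log X$, since their predicted total number then tends to zero. For almost all $S$ we reach this limit up to a constant factor.

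\begin{thm}\label{thm:most}
There are $A,c>0$, depending only on $n$ and $\eps$, with the following property. Let $(\log X)^A\le P\le X^{1/n-\eps}$ and $k\le c\log X$. For all but a proportion $O(P^{-c})$ of the sets $S$ of $k$ primes up to $P$, the average number of non-trivial elements of $\Cl(K)_S[2]$ is
$(1+O(P^{-c}))\,2^{1-r_1-r_2}\prod_{p\in S}\mu_p$.
\end{thm}

Corollary \ref{cor:ranges}(ii) and Theorems \ref{thm:types} and \ref{thm:most} also hold for $\Cl(K)^+_S$, with the same proofs and with $2^{-r_2}$ in place of $2^{1-r_1-r_2}$. There is also a version for the group $\Sel_2^S(K)$ of classes in $K^\times/K^{\times2}$ having even valuation at every prime not above $S$.

\begin{thm}\label{thm:selmer}
For $S$ as in Theorem \ref{thm:main}, the average size of $\Sel_2^S(K)$ is
\[
2^{|S|+1}+2^{r_1+r_2}\prod_{p\in S}\E_p(2^{g_p})+O(\cE).
\]
\end{thm}

\begin{remark}
Theorem \ref{thm:K} is proved by counting quartic fields with local conditions. Power savings are known for such counts; see Ellenberg, Pierce and Wood \cite{EPW} and Shankar and Tsimerman \cite{ST}. The error term in \cite{EPW} is explicit in the local conditions, but it grows like a power of $q_S$, so $q_S$ must be less than a small power of the discriminant. For $n\ge5$ and $S=\emptyset$, the main terms in Theorem \ref{thm:main} are due to Ho, Shankar and Varma \cite{HSV}, who proved them as upper bounds, and as equalities assuming a tail estimate. We need a tail estimate with a power saving, and we prove one in Section \ref{sec:tail}.
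\end{remark}

\begin{remark}
Some bound on the primes in $S$ is necessary. Given $X$, there is a prime $p$ that splits completely in the narrow Hilbert class fields of all the $K_f$, and the averages for $S=\{p\}$ are then those for $S=\emptyset$. We do not claim that the exponent $1/n$ is optimal.

One expects the asymptotic formula of Theorem \ref{thm:most} to hold with no exceptional sets $S$. We do not prove this. When $S$ consists of the first $k$ primes, Corollary \ref{cor:ranges}(ii) misses $k\asymp\log X$ by a factor of $\log\log X/\log\log\log X$. This is the same gap as between \cite{GR} and Montgomery's bound under the generalized Riemann hypothesis \cite{Mo}.
\end{remark}

\subsection{Methods and Organization}
Section \ref{sec:cft} identifies the characters of order two of $\Cl(K)_S$ with orbits of pairs of symmetric matrices, following Wood \cite{Wo} and \cite{HSV}. The condition at $p\in S$ becomes a condition on a Frobenius element in a fixed Galois cover.

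Section \ref{sec:local} shows that these conditions are independent in boxes much smaller than $q_S$. We use the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham and Ringrose \cite{GR}, together with a correlation estimate of the kind proved by Fouvry, Kowalski and Michel \cite{FKM}.

Section \ref{sec:tail} bounds the contribution of non-maximal orders, weighted by the size of the Selmer group. The unweighted problem was solved by Bhargava, Shankar and Wang \cite{BSW}. We use square roots of the inverse different, which Swaminathan \cite{Sw} also used to study class groups of binary forms, and we count them on a Lagrangian Grassmannian.

Section \ref{sec:count} combines these estimates with Bhargava's geometry of numbers. Sections \ref{sec:avg} and~\ref{sec:selmer} deduce the theorems.

\subsection{Notation}
\begin{itemize}
\item We write $n=2m+1$ and $x_+=\max(x,0)$. We may assume $\eps<1/10$.
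\item The positive constants $C,c,\delta$ may change from line to line. They and the implied constants never depend on $X$ or $S$.
\item $U$ is the space of binary $n$-ic forms, $\Delta$ is the discriminant, $f_0=f(1,0)$, and $\theta\in K_f$ is the class of $x$ modulo $f(x,1)$.
\item $V$ is the space of pairs of symmetric $n\times n$ matrices. For $v=(A,B)$, we put $f_v=(-1)^m\det(xA-yB)$, and we call $v$ maximal if $f_v$ is.
\item $|f|$ and $|v|$ are sup norms, and $\Sel_2(K)=\Sel_2^\emptyset(K)$.
\end{itemize}

\section{Class Field Theory}\label{sec:cft}

We use the following standard facts (see \cite[Sections 2 and 3]{HSV}). The ring $R_f$ is unchanged by $\SL_2(\Z)$. The set $M_p\subset U(\Z_p)$ of maximal forms is defined modulo $p^2$, consists of primitive forms, and has volume $1-O(p^{-2})$. If $p>n$ and $f$ is primitive at $p$, then a substitution in $\SL_2(\Z)$ makes $f_0$ a unit at $p$, and then $R_f\otimes\Z_p=\Z_p[\theta]$.

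Let $k$ be a field of characteristic not $2$, and let $v=(A,B)\in V(k)$ have $f=f_v$ with $f_0\Delta(f)\ne0$. Letting $\theta$ act by $A^{-1}B$ makes $k^n$ a free $K_f$-module of rank one. If $\lambda:K_f\to k$ is the coefficient of $\theta^{n-1}$, then
\begin{equation}\label{eq:alpha}
A(z,z')=\lambda(\alpha zz')/f_0,\qquad B(z,z')=\lambda(\alpha\theta zz')/f_0
\end{equation}
for some $\alpha\in K_f^\times$. Its class $\alpha_v$ modulo squares depends only on $v$.

\begin{proposition}[{\cite{Wo}, \cite[Section 2]{HSV}}]\label{prop:param}
Let $\Delta(f)\ne0$.
\begin{enumerate}[(A)]
\item The map $v\mapsto\alpha_v$ is a bijection from the $\SL_n(k)$-orbits above $f$ to the classes in $K_f^\times/K_f^{\times2}$ of square norm. The stabilizer of $v$ is the group of square roots of $1$ in $K_f$ of norm $1$.
\item If $f$ is maximal over $\Z$ or $\Z_p$, the same map is a bijection from the integral orbits above $f$ to those classes in (A) that have even valuation at every prime. The stabilizers are as in (A).
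\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:cft}
Let $f\in\cF(X)$. Then $|\Cl(K_f)^+_S[2]|-1$ is the number of $\SL_n(\Z)$-orbits above $f$ for which $\alpha_v\neq1$, the extension $K_f(\sqrt{\alpha_v})/K_f$ is unramified at all finite primes, and $\alpha_v$ is a square in $K_f\otimes\Q_p$ for all $p\in S$. For $\Cl(K_f)_S$, one also requires $\alpha_v$ to be totally positive.
\end{corollary}

\begin{proof}
By class field theory, the classes $\alpha$ satisfying these conditions correspond to the subgroups of index two. Each has even valuation everywhere. Its norm is a square, because $\Q(\sqrt{\mathrm{Nm}\,\alpha})$ is unramified at all finite primes.
\end{proof}

\begin{lemma}\label{lem:planes}
Over $\bar k$, the map $z\mapsto\langle z,\theta z,\dots,\theta^{m-1}z\rangle$ is a bijection from $\{z:\alpha z^2=1\}/\pm1$ to the set of $m$-dimensional subspaces isotropic for both $A$ and $B$.
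\end{lemma}

\begin{proof}
These subspaces are isotropic by \eqref{eq:alpha}. Each determines the line through $z$, as the set of vectors whose first $m-1$ images under $\theta$ stay in it.

Conversely, let $W$ be isotropic for both forms. Then $W$ and $\theta W$ lie in the $A$-orthogonal complement of $W$, which has dimension $m+1$. So $\theta z,\dots,\theta^{m-1}z\in W$ imposes at most $m-1$ linear conditions on $z\in W$. A non-zero solution has $\lambda(\alpha z^2\theta^j)=0$ for $j\le n-2$. Hence $\alpha z^2$ is a scalar, and it is non-zero because the algebra is reduced.
\end{proof}

These subspaces thus form a torsor under $\{\pm1\}^n/\pm1$, whose class is $\alpha_v$ modulo scalars. As $n$ is odd, this determines $\alpha_v$, and $\alpha_v=1$ exactly when one of the subspaces is rational. In particular $\alpha_v$ is compatible with changes of the variables $x,y$, and so is defined when $f_0=0$.

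Let $\widetilde V$ parametrize a point $v$ with $\Delta(f_v)\ne0$, an ordering of the roots of $f_v$, and a common isotropic $m$-dimensional subspace. It is an \'etale Galois cover with group $(\{\pm1\}^n/\pm1)\rtimes S_n$, and it is pulled back from the projective space of $V$. It is geometrically irreducible: it maps onto the irreducible variety of forms with ordered roots, and each fibre is a single $\SL_n$-orbit by Proposition \ref{prop:param} and Lemma \ref{lem:planes}. Over $\F_p$, the Frobenius class in this cover determines the factorization type of $f_v$ and whether $\alpha_v=1$.

\begin{lemma}\label{lem:modp}
Let $p>n$ and let $v\in V(\Z_p)$ be maximal. Whether $\alpha_v=1$ depends only on $v$ modulo $p$.
\end{lemma}

\begin{proof}
We may assume that $f_0$ is a unit. Then $\Z_p^n$ is free over the maximal order $\Z_p[\theta]$, and \eqref{eq:alpha} holds with $\alpha$ a unit. The reduction of $v$ determines the reduction of $\alpha$ up to squares. Now apply Hensel's lemma.
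\end{proof}

\section{Dealing With Many Local Conditions}\label{sec:local}

In this section we fix a homogeneous polynomial $\Delta$ in $N$ variables and a geometrically irreducible \'etale Galois cover of $\{\Delta\ne0\}$ over $\Q$ that is pulled back from projective space. We will use $\widetilde V$, and the $S_n$-cover of $U$ given by ordering the roots.

Let $p_0$ be a large constant and let $p>p_0$. Call $\Phi:\F_p^N\to[0,1]$ \emph{Frobenian} if, where $\Delta\ne0$, it depends only on the Frobenius class. Write $\overline\Phi$ for its mean. The symbol $\E$ denotes an average over a finite set.

\begin{lemma}\label{lem:corr}
There is a non-zero $G\in\Z[y_1,\dots,y_N]$ with the following property. Let $\Phi$ be Frobenian and $\Psi=\Phi-\overline\Phi$. If $h_1,\dots,h_J\in\F_p^N$ satisfy $G(h_i-h_j)\ne0$ for $i\ne j$, then
\[
\Big|\E_{x\in\F_p^N}\prod_{j=1}^J\Psi(x+h_j)\Big|\le C^Jp^{-1/2}.
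\]
\end{lemma}

\begin{proof}
By Bertini's theorem and spreading out, there is a non-zero integer polynomial $G_1(x,z)$ such that, if $G_1(x,z)\ne0$ in $\F_p$, then $\Delta(z)\ne0$ and the cover stays geometrically irreducible over the line $t\mapsto x+tz$. The resulting cover of $\mathbb P^1$ is tame and is unramified at $t=\infty$. Let $G_2(x,y,z)$ be the resultant in $t$ of $\Delta(x+tz)$ and $\Delta(x+y+tz)$. It is non-zero, as one sees by taking $y$ proportional to $z$. Let $G(y)$ be a non-zero coefficient of $G_2$, viewed as a polynomial in $x$ and $z$.

Write the average over $x$ as an average over $(x,z)$ of averages along the lines $x+tz$. For all but a proportion $O(J^2/p)$ of the pairs $(x,z)$, the $J$ covers of $\mathbb P^1$ obtained from the lines $x+h_j+tz$ are geometrically irreducible and have disjoint branch loci. Since $\mathbb P^1$ is geometrically simply connected, the geometric Galois group of their compositum is the full product.

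Let $\psi$ be the class function defining $\Phi$, minus its mean over the Galois group. Expanding in characters writes the product of the $J$ copies of $\psi$ as a sum of at most $C^J$ non-trivial irreducible characters of the product group, with coefficients and degrees at most $C^J$. There are $O(J)$ branch points. By Weil's bound, the average of this product over $t$ is at most $C^Jp^{-1/2}$ in absolute value.

The case $J=1$ shows that the group mean is $\overline\Phi+O(p^{-1/2})$. We may therefore replace $\psi$ by $\Psi$.
\end{proof}

\begin{proposition}\label{prop:vdc}
Let $\mathcal B$ be the set of integer points in a cube of large side $Y$. Let $S$ be a set of primes in $(p_0,Y^{1-\eps}]$, and let $\Phi_p$ be Frobenian for each $p\in S$. For any $v_0\in\Z^N$ and any $d$ prime to $q_S$,
\[
\E_{x\in\mathcal B}\prod_{p\in S}\Phi_p(v_0+dx)=\prod_{p\in S}\overline\Phi_p+O\big(C^{|S|}Y^{-\eps2^{-s_0-4}}\big),\qquad s_0=1+\frac{3\log q_S}{\log Y}.
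\]
\end{proposition}

\begin{proof}
For $q\mid q_S$, put $\Psi_q(x)=\prod_{p\mid q}(\Phi_p(v_0+dx)-\overline\Phi_p)$. This function has period $q$ and is bounded by $1$. It suffices to bound its average for each $q>1$. Its mean over a period is zero, so the average is $O(Y^{-1/2})$ if $q\le Y^{1/2}$.

Suppose $q>Y^{1/2}$, and put $H=\lfloor Y^{\eps/2}\rfloor$. Let $q_0$ be a prime factor of $q$ exceeding $H^{1/4}$ if there is one. Otherwise let $q_0$ be a divisor of $q$ in $(H^{1/4},H^{1/2}]$. Merging the remaining prime factors for as long as possible gives
\[
q=q_0q_1\cdots q_s,\qquad q_j\le Y^{1-\eps},\qquad 1\le s\le\min(s_0,|S|),
\]
where $q_1=1$ if $q=q_0$. With each $h_j$ ranging over $\{1,\dots,H\}^N$,
\[
\E_x\Psi_q(x)=\E_x\E_{h_1,\dots,h_s}\Psi_q(x+q_1h_1+\dots+q_sh_s)+O(sY^{-\eps/2}).
\]
The factor $\Psi_{q_j}$ on the right does not depend on $h_j$. Applying the Cauchy--Schwarz inequality once for each $j\ge1$ removes these factors. It shows that the $2^s$-th power of the double average is at most
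\begin{equation}\label{eq:box}
\E_{h^0,h^1}\E_x\prod_{\omega\in\{0,1\}^s}\Psi_{q_0}\Big(x+\sum_jq_jh_j^{\omega_j}\Big).
\end{equation}
At a cost of $O(Y^{-\eps})$ we may let $x$ range over $(\Z/q_0)^N$. The inner average then factors over the primes $p\mid q_0$. By Lemma \ref{lem:corr}, the factor at $p$ is at most $C^{2^s}p^{-1/2}$ unless $G$ vanishes modulo $p$ at $d$ times a difference of two of the $2^s$ shifts. Each such difference involves some $h_j^0$ with a coefficient that is invertible modulo $p$. By the Schwartz--Zippel bound, the exceptional case has probability $O(4^s/\min(p,H))$.

If $q_0$ is prime, it follows that \eqref{eq:box} is at most $C^{2^s}H^{-1/8}$. Otherwise $q_0\le H^{1/2}$, so at a cost of $O(sH^{-1/2})$ we may take all the $h_j^i$ to be uniform modulo $q_0$. They are then independent at the different primes, and the average is at most $\prod_{p\mid q_0}C^{2^s}p^{-1/2}$. In both cases \eqref{eq:box} is at most $C^{2^s|S|}Y^{-\eps/16}$. Taking the $2^s$-th root finishes the proof.
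\end{proof}

\section{Non-maximal Orders}\label{sec:tail}

\begin{proposition}\label{prop:tail}
For each $\eta>0$ there is $\delta>0$ such that
\[
\sum_f|\Sel_2(K_f)|\ll X^{n+1-\delta},
\]
where $f$ runs over the primitive irreducible forms with $|f|\le X$ that are not maximal at some prime $p>X^\eta$.
\end{proposition}

We will turn each Selmer element into a Lagrangian subspace that satisfies a condition of codimension two modulo $p$.

\subsection{Counting Lagrangians}
Let $\cL$ be the Lagrangian Grassmannian of the standard symplectic lattice $\Z^{2n}$. For a rational subspace $\Lambda$, let $\xi_\Lambda$ be its primitive Pl\"ucker vector. Its Euclidean length $H(\Lambda)=\|\xi_\Lambda\|$ is the covolume of $\Lambda\cap\Z^{2n}$. The variety of isotropic $k$-planes has Picard rank one and anticanonical bundle $\mathcal O(2n-k+1)$. The theorem of Franke, Manin and Tschinkel \cite{FMT} therefore gives
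\begin{equation}\label{eq:FMT}
\#\{\Lambda\text{ isotropic}:\dim\Lambda=k,\ H(\Lambda)\le y\}\ll y^{2n-k+1}.
\end{equation}
The next lemma is a version for $\cL$ of Ekedahl's geometric sieve (compare \cite{Bh2}).

\begin{lemma}\label{lem:sieve}
Let $Z\subset\cL$ be a closed subscheme over $\Z$, and let $\eta>0$. There is $\delta>0$ such that, among the $\Lambda\in\cL(\Q)$ with $H(\Lambda)\le X$,
\begin{enumerate}[(i)]
\item only $O(X^{n+1-\delta})$ lie in $Z(\Q)$, if $Z_\Q$ has codimension at least one, and
\item only $O(X^{n+1-\delta})$ reduce into $Z$ modulo some $p>X^\eta$, if $Z_\Q$ has codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lagrangians containing an isotropic $(n-1)$-plane $\Pi$ form a line $\ell_\Pi$. Their Pl\"ucker vectors are the primitive vectors in a lattice of rank two. This lattice has covolume $H(\Pi)^2$, since $H(\Pi^\perp)=H(\Pi)$. A rank two lattice of covolume $D$ has $O(1+X^2/D)$ primitive vectors of length at most $X$. So if we choose a sublattice of index at least $M$ for each $\Pi$ with $H(\Pi)\le y$, then by \eqref{eq:FMT} these sublattices account for
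\begin{equation}\label{eq:lines}
O(y^{n+2}+X^2y^n/M)
\end{equation}
Lagrangians of height at most $X$.

Let $\gamma>0$ be small, $y_0=X^{1-1/n-\gamma}$ and $y_1=X^{1-1/n+n\gamma}$. By \eqref{eq:lines} we may discard the $O(X^{n+1-n\gamma})$ Lagrangians that contain a plane $\Pi$ with $H(\Pi)\le y_0$. Let $\Lambda$ be one of the others. A primitive vector $u$ in the dual of $\Lambda\cap\Z^{2n}$ satisfies $H(\ker u)=H(\Lambda)\|u\|$. By Minkowski's theorem, the dual has a basis $u_1,\dots,u_n$ with $\prod H(\ker u_i)\ll X^{n-1}$. Each factor exceeds $y_0$, so each is $O(y_1)$. Hence $H(\ker u)\ll y_1$ for every non-zero $u=\sum c_iu_i$ with bounded integers $c_i$. Call such $u$ \emph{small}. The line $\ell_{\ker u}$ has tangent direction $u^2$ in $T_\Lambda\cL=\mathrm{Sym}^2\Lambda^*$, and the squares span this space, also modulo odd primes.

We prove each part by induction on $\dim Z_\Q$. Ignoring finitely many primes, we may take $Z$ to be the closure of its reduced generic fibre. By induction, we need only count $\Lambda$ that are, or reduce to, smooth points of $Z$. At such a point, the $u$ whose lines lie in $Z$ are zeros of a non-zero quadratic form.

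In (i), some small $u$ therefore gives a line not contained in $Z$. This line has $O(1)$ points in $Z$. There are $O(y_1^{n+2})=O(X^{n+1-2/n+O(\gamma)})$ possible lines, which proves (i).

In (ii), the lines through a point form a $\mathbb P^{n-1}$, so a dimension count shows that the generic line misses $Z_\Q$. Hence there is an integral form $F$ in the Pl\"ucker coordinates of $\Pi$, not vanishing for all $\Pi$, such that $p\mid F(\Pi)$ whenever $\ell_\Pi$ meets $Z$ modulo a large prime $p$. By (i), we may discard those $\Lambda$ for which $F$ vanishes on every $\Pi\subset\Lambda$. For the rest, we can choose a small $u$ avoiding both a hypersurface of bounded degree over $\Q$ and a quadric modulo $p$. Then $\Pi=\ker u$ has $F(\Pi)\ne0$, and $\ell_\Pi$ is not contained in $Z$ modulo $p$.

Given $\Pi$, there are $O(1)$ primes $p>X^\eta$ dividing $F(\Pi)$. Each gives $O(1)$ points of $\ell_\Pi(\F_p)$, and each point gives a sublattice of index $p$. By \eqref{eq:lines}, the total is
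$O(X^{n+1-2/n+O(\gamma)}+X^{n+1-\eta+O(\gamma)})$.
\end{proof}

Now let $a\in\mathrm{Sp}_{2n}(\R)$ be diagonal with positive entries. Let $E_t$ be the span of the basis vectors on which $a$ acts by at most $e^t$. The \emph{weights} $\nu_1\le\dots\le\nu_n$ of $\Lambda$ are defined by letting $\nu_i$ be the least $t$ with $\dim(\Lambda\cap E_t)\ge i$.

\begin{lemma}\label{lem:cells}
Uniformly in $a$, the number of $\Lambda\in\cL(\Q)$ with given weights and $\|a\xi_\Lambda\|\le X$ is
\[
\ll X^{n+1}\exp\sum_{i\le j}(-\nu_i-\nu_j)_+ .
\]
\end{lemma}

\begin{proof}
Among the finitely many Borel subgroups containing the diagonal torus, choose one whose unipotent radical $\mathcal N$ is not expanded by $u\mapsto aua^{-1}$. Then $\mathcal N$ preserves each $E_t$. By the Bruhat decomposition, $\cL(\Q)$ is the union of the $\mathcal N(\Q)$-orbits of the coordinate Lagrangians, and the weights are constant on each. Fix one such cell, with base point $\Lambda_0$ and stabilizer $\mathcal N_0$, and put
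\[
I(a,X)=\int_{\mathcal N(\R)/\mathcal N(\Z)}\#\{\Lambda\text{ in the cell}:\|au\xi_\Lambda\|\le X\}\,du .
\]
For $u$ in a bounded fundamental domain, $aua^{-1}$ is bounded. So the number we want is $O(I(a,CX))$. Also $I(1,y)\ll y^{n+1}$ for all $y>0$, by \eqref{eq:FMT}.

On unfolding, each $\mathcal N(\Z)$-orbit in the cell contributes
\[
b\cdot\vol\{u\in\mathcal N(\R)/\mathcal N_0(\R):b'\|au\xi_{\Lambda_0}\|\le X\},
\]
where $b,b'>0$ do not depend on $a$ or $X$. We have $au\xi_{\Lambda_0}=e^{\sum\nu_i}(aua^{-1})\xi_{\Lambda_0}$. The eigenvalues of $a$ on $T_{\Lambda_0}\cL$ are the $e^{-\nu_i-\nu_j}$ with $i\le j$. The tangent space of the cell contains every contracted direction and no expanded one. Substituting for $aua^{-1}$ therefore gives
\[
I(a,X)=\exp\Big(\sum_{i\le j}(\nu_i+\nu_j)_+\Big)\,I\big(1,Xe^{-\sum\nu_i}\big).
\]
The lemma follows because $\sum_{i\le j}(\nu_i+\nu_j)=(n+1)\sum\nu_i$.
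\end{proof}

\subsection{Proof of Proposition \ref{prop:tail}}
Let $f$ occur in the sum, and let $\mathfrak d$ be the different of $K=K_f$. By Hecke's theorem \cite[Theorem 176]{He}, the class of $\mathfrak d$ is a square. So there are exactly $|\Sel_2(K)|$ classes $\beta\in K^\times/K^{\times2}$ such that $\beta I^2=\mathfrak d^{-1}$ for some fractional ideal $I$ of the maximal order. With the form $\Tr(\beta zz')$, the lattice $I$ is unimodular. There are finitely many unimodular lattices of rank $n$, so we may fix one, $L$, and identify $I$ with it.

The lattice $L\oplus L$, with the form $z_1\cdot z_2'-z_2\cdot z_1'$, is isomorphic to the standard symplectic lattice. The graph $\Lambda=\{(\theta z,z)\}$ is Lagrangian. Its $\mathrm O(L)$-orbit determines $\pm f$ and the class of $\beta$. It is therefore enough to count the orbits that arise.

Let $Z$ be the locus of Lagrangians that meet $\{(xz,yz):z\in L\}$ in dimension at least two for some $(x:y)\in\mathbb P^1$. For fixed $(x:y)$ this is the condition that a symmetric matrix have corank at least two, which has codimension three. So $Z$ has codimension at least two.

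If $f$ is not maximal at $p>n$, then $\Lambda$ reduces into $Z$ modulo $p$. Indeed, we may assume $f_0$ is a unit at $p$, so that $\theta$ preserves $L\otimes\Z_p$. If every eigenspace of $\theta$ over $\overline\F_p$ were a line, then $L\otimes\Z_p$ would be free of rank one over $\Z_p[\theta]$. This is impossible, since it is stable under the strictly larger maximal order.

Next we bound the height. The positive definite form $\sum_{\iota:K\to\mathbb C}|\iota\beta||\iota z|^2$ is a majorant of $L$, and gives $L$ covolume one. By Gauss's lemma, $L\cap\theta^{-1}L$ has index $|f_0|$ in $L$. With respect to this majorant, $\Lambda$ thus has height
\[
|f_0|\prod_\iota(1+|\iota\theta|^2)^{1/2}\ll|f|\le X.
\]

We now use reduction theory for $\mathrm O(L)$ \cite{Bo}. Let $h$ be the Witt index of $L\otimes\Q$. After applying an element of $\mathrm O(L)$, the majorant is within a bounded factor of the metric in which $w_1,\dots,w_n$ are orthogonal of lengths $e^{\tau_1},\dots,e^{\tau_n}$. Here $(w_i)$ is one of finitely many Witt bases, with hyperbolic pairs $w_i,w_{n+1-i}$ for $i\le h$. The $\tau_i$ are integers with
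\[
\tau_1\le\dots\le\tau_n,\qquad\tau_{n+1-i}=-\tau_i,\qquad\tau_i=0\ \text{ for }h<i\le n-h .
\]
Passing to the symplectic basis formed from $(w_i)$ and its dual changes heights by bounded factors, so Lemma \ref{lem:cells} applies.

Since $f$ is irreducible, $\theta$ preserves no $\langle w_1,\dots,w_i\rangle$ with $0<i<n$. Hence $\nu_i\ge\tau_{i+1}$ for $i<n$, and $\nu_n\ge\tau_n$. Put $D=\sum_{k<l}(-\tau_k-\tau_l)_+$. As $\tau_{m+1}=0$,
\[
\sum_{i\le j}(-\nu_i-\nu_j)_+\le\sum_{2\le k\le l}(-\tau_k-\tau_l)_+
=D-\sum_{l\ge2}\big(|\tau_1|-|\tau_l|\big)\le D-|\tau_1| .
\]
The number $D$ is the sum of the positive roots at $\tau$. So the unipotent radical attached to the Witt basis contains $\gg e^D$ elements of $\mathrm O(L)$ that distort our metric by a bounded factor. They move $\Lambda$ to distinct points, since its stabilizer is $\pm1$. Thus $O(X^{n+1}e^{-|\tau_1|})$ orbits have a given $\tau$.

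For any small $\gamma>0$, the orbits with $|\tau_1|>\gamma\log X$ number $O(X^{n+1-\gamma/2})$. Each remaining orbit contains a point with $H(\Lambda)\ll X^{1+n\gamma}$, and Lemma \ref{lem:sieve}(ii), with $\eta/2$ in place of $\eta$, applies to these points. Taking $\gamma$ small enough proves the proposition.\qed

\section{Counting Fields}\label{sec:count}

In both families, $\cF(X)$ is the set of maximal $S_n$-forms in $X\Omega$ for a semialgebraic set $\Omega\subset U(\R)$. In (H), $\Omega$ is bounded. In (D), the reduction theory of binary cubic forms lets us choose $\Omega$ so that it meets each $\GL_2(\Z)$-orbit at most once and lies in $\mathfrak S\Omega_0$, where $\mathfrak S\subset\SL_2(\R)$ is a Siegel set and $\Omega_0$ is bounded. In (H) we put $\mathfrak S=\{1\}$. Let $\kappa=\vol(\Omega)\prod_p\vol(M_p)$.

\begin{proposition}\label{prop:count}
Let $S$ be as in Theorem \ref{thm:main}. For $p\in S$, let $\phi_p$ be a $[0,1]$-valued function of the factorization type of $f$ modulo $p$, and put $\phi=\prod_{p\in S}\phi_p$. Uniformly in the $\phi_p$,
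\begin{align}
\sum_{f\in\cF(X)}\phi(f)&=\kappa X^{n+1}\Big(\prod_{p\in S}\E_p(\phi_p)+O(\cE)\Big),\label{eq:forms}\\
\sum_{f\in\cF(X)}\phi(f)\big(|\Cl(K_f)_S[2]|-1\big)&=\kappa X^{n+1}\Big(2^{1-r_1-r_2}\prod_{p\in S}\E_p(2^{1-g_p}\phi_p)+O(\cE)\Big).\label{eq:classes}
\end{align}
Formula \eqref{eq:classes} holds for $\Cl(K_f)^+_S$ with $2^{-r_2}$ in place of $2^{1-r_1-r_2}$.
\end{proposition}

Put $N=\dim V=n(n+1)$ and $T=X^{1/n}$, so that $T^N=X^{n+1}$. Call $v\in V(\Z)$ \emph{generic} if $f_v$ has Galois group $S_n$ and $\alpha_v\ne1$.

\subsection{The cusp}
Every real orbit above $f$ contains a point with $|v|\ll|f|^{1/n}$. To see this, split $f$ into real linear and quadratic factors of balanced sizes and put $v$ in block diagonal form. We may therefore choose a semialgebraic set $\mathcal R$, contained in $\mathfrak S$ times a bounded set, with one point in each allowed $\SL_n(\R)$-orbit above $\Omega$. For $\Cl(K)_S$ we allow only the orbit with $\alpha_v=1$. For $\Cl(K)_S^+$ we allow all $2^{r_1-1}$ orbits.

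Let $\mathcal D$ be a semialgebraic fundamental domain for $\SL_n(\Z)\backslash\SL_n(\R)$ inside a Siegel set, and put
\[
w(v)=2^{1-r_1-r_2}\,\#\{(g,v')\in\mathcal D\times\mathcal R:gv'=v\}.
\]
Real stabilizers have order $2^{r_1+r_2-1}$. So $\sum_{\gamma\in\SL_n(\Z)}w(\gamma v)$ is $1$ on the allowed orbits above $\Omega$ and is $0$ elsewhere. Generic points have trivial stabilizer in $\SL_n(\Z)$, so summing $w(v/T)$ over them counts orbits above $X\Omega$.

The following is a form of the cusp estimate in \cite[Section 4]{HSV}.

\begin{lemma}\label{lem:cusp}
For $R\ge2$, the sum of $w(v/T)$ over generic $v$ with $|v|>RT$ is $O(T^NR^{-\delta})$. The same bound holds for its integral over $|v|>RT$.
\end{lemma}

\begin{proof}
The support of $w(v/T)$ is covered by the boxes
\[
|a_{ij}|\le e^{t-\sigma+\tau_i+\tau_j},\qquad|b_{ij}|\le e^{t+\sigma+\tau_i+\tau_j}.
\]
Here $t=\log T+O(1)$, and $\sigma\ge0$ and $\tau_1\le\dots\le\tau_n$ are integers with $\sum\tau_i=0$. In (H) we have $\sigma=0$, and we ignore $\SL_2$ below. It suffices to show that each box contributes $O(T^Ne^{-\delta(\sigma+|\tau|)})$.

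Put $D=2\sigma+\sum_{k<l}(\tau_l-\tau_k)$. At least $e^D$ lower triangular unipotent elements of $\SL_2(\Z)\times\SL_n(\Z)$ map the box into the same box with $t$ increased by a constant. The sum of $w$ over an orbit of this unipotent group is at most $1$. So the contribution is at most $e^{-D}$ times the number of generic points in the larger box, or times its volume. This settles the integral.

Suppose that the larger box contains a generic point, and let $t$ now refer to that box. Since $\det A\ne0$, $f_v$ is irreducible and $\alpha_v\ne1$, we have respectively
\begin{gather*}
x_l:=t-\sigma+\tau_l+\tau_{n+1-l}\ge0,\qquad y_l:=t+\sigma+\tau_l+\tau_{n-l}\ge0\quad(l<n),\\
t+\sigma+2\tau_m\ge0 .
\end{gather*}
The box has $O(T^Ne^{Q})$ integer points, where
\[
Q=\sum_{i\le j}(-t+\sigma-\tau_i-\tau_j)_++\sum_{i\le j}(-t-\sigma-\tau_i-\tau_j)_+ .
\]
In the first sum only terms with $i+j\le n$ matter, and we put $(k,l)=(j,n+1-i)$. In the second only terms with $i+j<n$ matter, and we put $(k,l)=(i,n-j)$. Each pair $k<l$ occurs exactly once, and
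\begin{equation}\label{eq:saving}
D-Q=2\sigma+\sum_{\substack{k<l\\k+l>n}}\min(\tau_l-\tau_k,x_l)+\sum_{\substack{k<l\\k+l\le n}}\min(\tau_l-\tau_k,y_l).
\end{equation}
This is continuous and homogeneous in $(t,\sigma,\tau)$, and is independent of $t$ once $t\ge4(\sigma+|\tau|)$. By compactness, it is enough to show that it vanishes only if $\sigma=0$ and $\tau=0$.

Suppose that it vanishes and $\tau\ne0$. Then $\sigma=0$, and the pair $(1,n)$ gives $t=-\tau_1-\tau_n$. Let $b$ be the number of $i$ with $\tau_i=\tau_1$. From $y_b\ge0$ we get $\tau_{n-b}=\tau_n$, so $b\le m$. The pairs $(1,l)$ with $m<l<n$ give $y_l=0$. Since $y_l=y_{n-l}$, every $y_l$ is zero. Combining $y_m=0$ with $t+2\tau_m\ge0$ gives $\tau_{m+1}=-t/2$. For $l\ge m+2$ we have $x_l=y_{l-1}+\tau_l-\tau_{l-1}$, so the pair $(l-1,l)$ gives $\tau_l=\tau_{l-1}$. Hence $\tau_n=-t/2=\tau_1$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
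For maximal $v\in V(\Z_p)$, define $\Phi_p(v)$ as follows. If $p\in S$, it is $\phi_p(f_v)$ when $\alpha_v=1$ and is $0$ otherwise. If $p\notin S$, it is $1$ when $\alpha_v$ defines an unramified extension and is $0$ otherwise. We extend $\Phi_p$ to all of $V(\Z_p)$:
\begin{itemize}
\item For $p\le p_0$, extend by $0$. By Krasner's lemma and compactness, these functions have a common period $d_0$ depending only on $n$.
\item For $p>p_0$ outside $S$, take $\Phi_p=1$.
\item For $p>p_0$ in $S$, Lemma \ref{lem:modp} lets us take $\Phi_p$ to be a Frobenian function on $V(\F_p)$ for the cover $\widetilde V$.
\end{itemize}
Put $\Phi=\prod_p\Phi_p$. By Corollary \ref{cor:cft}, the left side of \eqref{eq:classes} is the sum of $w(v/T)\Phi(v)$ over generic maximal $v$.

Let $\eta=\eps/(5n)$ and $2\le R\le T$. By Lemma \ref{lem:cusp} we may restrict to $|v|\le RT$, at a cost of $O(T^NR^{-\delta})$. Call an error \emph{acceptable} if it is $O(R^NT^{N-\delta})$ with $\delta$ independent of $R$. At the end we take $R$ to be a small enough power of $T$.

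\smallskip\noindent\emph{Step 1: large primes.}
We show that dropping maximality at the primes $p>X^\eta$ is acceptable. Let $Z\subset V$ be the locus where $f_v=0$ or some member of the pencil has corank at least two. It has codimension at least two. By \cite[Theorem 3.3]{Bh2}, the number of $v$ with $|v|\le RT$ that reduce into $Z$ modulo some $p>X^\eta$ is $O((RT)^NX^{-\eta}+(RT)^{N-1})$. Discard these.

Now fix an irreducible $f$ that is maximal at all $p\le X^\eta$ and has a remaining point above it. Then $f$ is primitive. It is non-maximal at $O(1)$ primes, since these divide $\Delta(f)$. We claim that $O(|\Sel_2(K_f)|)$ of the remaining orbits lie above $f$.

By Proposition \ref{prop:param}, $\alpha_v$ has even valuation away from the non-maximal primes, so it takes $O(|\Sel_2(K_f)|)$ values. The integral orbits in one rational orbit are determined by lattices in $K_f$, and the lattice is unique at each maximal prime. At a non-maximal prime, arrange that $f_0$ is a unit and put $R_p=\Z_p[\theta]$. Since $v$ does not reduce into $Z$, the lattice is $zR_p$ for some $z$, and it is self-dual for $A$. This determines $z^2$ up to $R_p^\times$, which leaves at most $2^n|R_p^\times/R_p^{\times2}|\le4^n$ lattices. The claim follows.

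Each orbit has total weight at most $1$, and $|f_v|\ll R^nX$. So Proposition \ref{prop:tail} shows that the non-maximal $f$ make an acceptable contribution.

\smallskip\noindent\emph{Step 2: non-generic points.}
Because $\widetilde V$ is irreducible, the non-generic points lie in a thin set. By Cohen's theorem \cite{Co}, there are $O((RT)^{N-1/2}\log T)$ of them with $|v|\le RT$. We may therefore include them.

\smallskip\noindent\emph{Step 3: small primes.}
For squarefree $d$, let $\chi_d$ be the indicator function of being non-maximal at every $p\mid d$. It has period $d^2$. Formula \eqref{eq:mass} below, applied with $S=\emptyset$, shows that $\chi_p$ has mean $O(p^{-2})$. So $\chi_d$ has mean $O(d^{-3/2})$.

We replace the condition of maximality at all $p\le X^\eta$ by the weight $\sum_{d\le X^\eta}\mu(d)\chi_d(v)$, where $\mu$ is the M\"obius function. The two agree unless $\chi_d(v)=1$ for some $d\in(X^\eta,X^{2\eta}]$, which happens for $O((RT)^NX^{-\eta/2})$ points. The difference is at most $X^{o(1)}$ when $\Delta(f_v)\neq0$, by the divisor bound. It is $O(X^\eta)$ at the $O((RT)^{N-1})$ other points. So the replacement is acceptable.

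\smallskip\noindent\emph{Step 4: the primes in $S$.}
Cut $V(\R)$ into cubes of side $T^{1-\eps}$. As $w$ is semialgebraic, the truncated weight is constant on all but $O((RT^\eps)^{N-1})$ of them. The exceptional cubes make an acceptable contribution, since $X^\eta=T^{\eps/5}$.

Take one of the other cubes and a squarefree $d\le X^\eta$. Split the cube into residue classes modulo $d'=d_0d^2$. The function $\chi_d\prod_{p\mid d'}\Phi_p$ is constant on each class. Each class is parametrized by a cube of side $Y\ge T^{1-2\eps}$, and every $p\in S$ satisfies $p\le T^{1-3\eps}\le Y^{1-\eps}$. Proposition \ref{prop:vdc} applies to the primes of $S$ not dividing $d'$, with $s_0\le1+6n\rho$. Hence the sum of $\chi_d\Phi$ over the cube, divided by its volume, is
\[
\int_{V(\widehat\Z)}\chi_d\Phi+O(d^{-3/2}\cE).
\]
Sum over $d$ and over the cubes, complete the sum over $d$, and apply Lemma \ref{lem:cusp} to the integral of $w$. With our choice of $R$, the left side of \eqref{eq:classes} becomes
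\begin{equation}\label{eq:volumes}
T^N\Big(\int_{V(\R)}w\cdot\prod_p\int_{v\in V(\Z_p)\text{ maximal}}\Phi_p+O(\cE)\Big).
\end{equation}

\smallskip\noindent\emph{Step 5: the volumes.}
We use the change of variables formula \cite[Section 6]{HSV}. There is $J\in\Q^\times$ such that, for $k=\R$ or $\Q_p$ and any measurable $\Psi\ge0$,
\[
\int_{V(k)}\Psi=|J|_k\int_{U(k)}\sum_v\frac1{|\mathrm{Stab}(v)|}\int_{\SL_n(k)}\Psi(gv)\,dg\,df,
\]
where $v$ runs over the orbits above $f$. Thus $\int w$ is $|J|\vol(\mathcal D)\vol(\Omega)$ times $2^{1-r_1-r_2}$, or times $2^{-r_2}$ in the narrow case.

At $p$, the stabilizer has order $2^{g_p-1}$. There are $2^{g_p}$ unramified classes. As $n$ is odd, the norm maps them onto the two unramified classes of $\Q_p$, so $2^{g_p-1}$ of them have square norm. By Proposition \ref{prop:param},
\begin{equation}\label{eq:mass}
\int_{v\text{ maximal}}\Phi_p=|J|_p\vol(\SL_n(\Z_p))\vol(M_p)\cdot
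\begin{cases}\E_p(2^{1-g_p}\phi_p)&p\in S,\\1&p\notin S.\end{cases}
\end{equation}
The Tamagawa number of $\SL_n$ is $1$. So \eqref{eq:volumes} and the product formula give \eqref{eq:classes}.

\smallskip
To prove \eqref{eq:forms}, run Steps 1--4 on $U$, with $T=X$, with $w$ the indicator function of $\Omega$, with $\Phi=\phi$, and with the $S_n$-cover. In the cusp, a box has sides $\asymp Xe^{(2i-n)\sigma}$ for $0\le i\le n$. It contains $O(X^{n+1})$ forms with $f_0\ne0$, and so contributes $O(X^{n+1}e^{-2\sigma})$. In Step 1, the forms divisible by a prime $p>X^\eta$ are negligible, and Proposition \ref{prop:tail} bounds the rest because $|\Sel_2(K_f)|\ge1$.\qed

\section{Averages}\label{sec:avg}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take every $\phi_p=1$ and divide \eqref{eq:classes} by \eqref{eq:forms}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ranges}]
We start with (ii). Since $\mu_p\ge2^{1-n}$, the relative error is at most
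\begin{equation}\label{eq:relative}
\exp\big(O(1+|S|)-\delta e^{-C\rho}\log X\big).
\end{equation}
Take $c$ small. In the first case $\rho\le|S|$, so $e^{-C\rho}\ge(\log X)^{-1/4}$. In the second case $e^{-C\rho}\ge(\log\log X)^{-1/2}$ and $|S|\ll\log X\log\log\log X/\log\log X$. In both cases \eqref{eq:relative} is $O(e^{-\sqrt{\log X}})$.

For (i), we may assume $|S|>c\log\log X$. Shrinking $S$ can only enlarge $\Cl(K)_S[2]$ and $\Cl(K)^+_S[2]$. Apply (ii) to a subset of size $\lfloor c\log\log X\rfloor$. Since $\sup_p\mu_p<1$, both the average and the predicted value are $1+O((\log X)^{-c'})$ for some $c'>0$.

For (iii), apply (ii) to the set of all $p\le\frac c2\log X\log\log\log X$. For every large $X$ this gives a field with $\Cl(K)_S[2]\ne0$ and $|\Disc(K)|\ll X^{2n-2}$. A given field occurs only for bounded $X$, since finitely many primes generate its class group. Decreasing $c$ gives all three parts.
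\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
Let $\phi_p$ be the indicator function of the prescribed type. Then $\E_p(\phi_p)$ is bounded below independently of $p$, and $\E_p(2^{1-g_p}\phi_p)=2^{1-g_p}\E_p(\phi_p)$. The relative errors in \eqref{eq:forms} and \eqref{eq:classes} are therefore of the form \eqref{eq:relative}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Let $\mathcal X$ be the set of pairs $(f,\chi)$, with $f\in\cF(X)$ and $\chi$ a character of $\Cl(K_f)$ of order two. Give it the uniform probability measure. Let $\zeta_p=1/\mu_p$ if $\chi$ is trivial on all primes above $p$, and $\zeta_p=0$ otherwise. By Theorem \ref{thm:main} for the empty set, it suffices to show that $\E\prod_{p\in S}\zeta_p=1+O(P^{-c})$ for all but the stated proportion of $S$.

Let $t=2\lfloor\log X/\log P\rfloor$, so that $X\le P^t\le X^2$. A set $S'$ of at most $t$ primes up to $P$ has $\rho\le2$. Theorem \ref{thm:main} gives
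\[
\E\prod_{p\in S'}\zeta_p=1+O(C^tX^{-\delta_1})
\]
for some fixed $0<\delta_1\le1/2$. Since $\zeta_p^2=\zeta_p/\mu_p$, the joint moments of order at most $t$ agree with those of independent variables, up to $O(C^tX^{-\delta_1})$.

Let $(\zeta_p')$ be an independent copy of $(\zeta_p)$, and put
\[
D_1=\frac1{\pi(P)}\sum_{p\le P}(\zeta_p-1),\qquad D_2=\frac1{\pi(P)}\sum_{p\le P}(\zeta_p\zeta_p'-1).
\]
The moment bound for sums of independent bounded variables of mean zero gives
\[
\E D_j^t\ll(Ct/\pi(P))^{t/2}+C^tX^{-\delta_1}.
\]
Take $A=16/\delta_1$. By Markov's inequality, $|D_j|\le P^{-\delta_1/8}$ outside an event of probability $O(X^{-\delta_1/2})$. We always have $0\le1+D_j\le4^n$. So for $k\le c\log X$ with $c$ small,
\[
\E(1+D_j)^k=1+O\big(kP^{-\delta_1/8}+4^{nk}X^{-\delta_1/2}\big)=1+O(P^{-\delta_1/16}).
\]

Now choose primes $p_1,\dots,p_k\le P$ independently and uniformly, and let $Z=\E\prod_i\zeta_{p_i}$, the average being over $\mathcal X$. The mean of $Z^j$ over the choice of primes is $\E(1+D_j)^k$ for $j=1,2$. Hence $(Z-1)^2$ has mean $O(P^{-\delta_1/16})$. The primes are distinct with probability $1-O(k^2/\pi(P))$, and Chebyshev's inequality completes the proof.
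\end{proof}

\section{Selmer Groups}\label{sec:selmer}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
The group $\Sel_2^S(K)$ is an extension of $\Cl(K)_S[2]$ by the $S$-units modulo squares (see \cite{Kl}). By the unit theorem,
\[
|\Sel_2^S(K)|=2^{r_1+r_2}\,|\Cl(K)_S[2]|\prod_{p\in S}2^{g_p}.
\]
For a maximal form, $g_p$ is the number of distinct irreducible factors modulo $p$. So we may apply Proposition \ref{prop:count} with $\phi_p=2^{g_p-n}$. After enlarging $C$, it shows that $\prod_{p\in S}2^{g_p}$ has average $\prod_{p\in S}\E_p(2^{g_p})+O(\cE)$, and that $(|\Cl(K)_S[2]|-1)\prod_{p\in S}2^{g_p}$ has average $2^{|S|+1-r_1-r_2}+O(\cE)$. Adding these and multiplying by $2^{r_1+r_2}$ gives the result.
\end{proof}

\begin{thebibliography}{FKM}

\bibitem[Bh1]{Bh1} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).

\bibitem[Bh2]{Bh2} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

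\bibitem[BSW]{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants II}, Forum Math. Pi 13 (2025).

\bibitem[BV]{BV} M. Bhargava and I. Varma, \emph{On the mean number of 2-torsion elements in the class groups, narrow class groups, and ideal groups of cubic orders and fields}, Duke Math. J. 164 (2015).

\bibitem[Bo]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[CL]{CL} H. Cohen and H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984.

\bibitem[Co]{Co} S. D. Cohen, \emph{The distribution of Galois groups and Hilbert's irreducibility theorem}, Proc. London Math. Soc. 43 (1981).

\bibitem[EPW]{EPW} J. Ellenberg, L. B. Pierce and M. M. Wood, \emph{On $\ell$-torsion in class groups of number fields}, Algebra Number Theory 11 (2017).

\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski and P. Michel, \emph{An inverse theorem for Gowers norms of trace functions over $\F_p$}, Math. Proc. Cambridge Philos. Soc. 155 (2013).

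\bibitem[FMT]{FMT} J. Franke, Yu. I. Manin and Y. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[GR]{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, in Analytic Number Theory, Progr. Math. 85, Birkh\"auser, 1990.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).

\bibitem[He]{He} E. Hecke, \emph{Lectures on the theory of algebraic numbers}, Grad. Texts in Math. 77, Springer, 1981.

\bibitem[HSV]{HSV} W. Ho, A. Shankar and I. Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. 167 (2018).

\bibitem[Kl]{Kl} Z. Klagsbrun, \emph{Two-torsion subgroups of class groups of cubic fields}, arXiv:1701.02838.

\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

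\bibitem[ST]{ST} A. Shankar and J. Tsimerman, \emph{Secondary terms in the counting functions of quartic fields II}, arXiv:2508.08527.

\bibitem[Sw]{Sw} A. Swaminathan, \emph{A new parametrization for ideal classes in rings defined by binary forms, and applications}, arXiv:2011.13578.

\bibitem[Wo]{Wo} M. M. Wood, \emph{Parametrization of ideal classes in rings associated to binary forms}, J. Reine Angew. Math. 689 (2014).

\end{thebibliography}

\end{document}
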